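\documentclass{amsart}

\usepackage{amssymb, enumerate}

\newcommand \bc{\mathbb{C}}
\newcommand \br{\mathbb{R}}
\newcommand \ga{\mathfrak{a}}
\newcommand \gv{\mathfrak{v}}
\newcommand \gw{\mathfrak{w}}
\newcommand \gz{\mathfrak{z}}
\newcommand \gsp{\mathfrak{sp}}
\newcommand \cA{\mathcal{A}}
\newcommand \cB{\mathcal{B}}
\newcommand \cK{\mathcal{K}}
\newcommand \cR{\mathcal{R}}
\newcommand \cW{\mathcal{W}}
\newcommand \<{\langle}
\renewcommand \>{\rangle}
\newcommand \ve {\varepsilon}
\newcommand \vs {\varsigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\theoremstyle{definition}
\newtheorem{definition}{Definition}

\begin{document}

\title{The classification of harmonic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


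\begin{abstract}
We prove that a complete, simply connected harmonic manifold of any dimension is, up to scaling, a Euclidean space, a rank-one symmetric space or a Damek--Ricci space. In particular, it is homogeneous.
\end{abstract}

\maketitle

\section{Introduction}
\label{s:intro}

In what follows, $M$ is a connected, complete Riemannian manifold of dimension $n \ge 2$, with curvature tensor $R$ and sectional curvature $K$. Geodesics have unit speed. The \emph{Jacobi operator} of a unit vector $v$ is the operator $R_v=R(\cdot,v)v$ on $v^\perp$. Along a geodesic $\gamma$ we write $R(t)$ for the matrix of $R_{\dot\gamma(t)}$ in a parallel orthonormal frame. A \emph{Jacobi tensor} is a matrix solution of $Y''+RY=0$.

\begin{definition}\label{d:harm}
The manifold $M$ is \emph{harmonic} if, for the Jacobi tensor with $Y(0)=0$ and $Y'(0)=I$, the function $\Theta(r)=\det Y(r)$ is the same for all geodesics. We call $\Theta$ the \emph{density} of $M$.
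\end{definition}

Flat and rank-one symmetric spaces are harmonic. The other known examples come from Clifford modules.

\begin{definition}\label{d:dr}
Let $\gv$ and $\gz$ be Euclidean spaces of dimensions $p,k\ge 1$, let $\omega:\Lambda^2\gv\to\gz$ be linear, and put $\<J_zX,Y\>=\<z,\omega(X,Y)\>$. Let $N$ be the simply connected two-step nilpotent group with bracket $\omega$, with exponential coordinates $(X,Z)$. If $J_z^2=-|z|^2$ for all $z\in\gz$, then $\br\times N$ with the metric
\begin{equation}\label{eq:dr}
g_0=dt^2+e^t|dX|^2+e^{2t}|dZ-\tfrac12\omega(X,dX)|^2
\end{equation}
is called a \emph{Damek--Ricci space}.
\end{definition}

These spaces are homogeneous, harmonic and nonpositively curved \cite{DR, BTV}. The $t$-lines, which we call \emph{vertical} geodesics, have a common endpoint $\infty$ as $t\to-\infty$. The symmetric Damek--Ricci spaces are the complex, quaternionic and Cayley hyperbolic spaces. In all the others, the smallest of which has dimension $7$, every isometry fixes $\infty$.

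Two classical problems ask how far a manifold is determined by isotropy of its Jacobi equation. In Osserman's problem one assumes that the spectrum of $R_v$ is constant; see \cite{C, N2}. A basic tool there is the duality principle of Raki\'c \cite{R}: for unit vectors $X\perp Y$, if $Y$ is an eigenvector of $R_X$, then $X$ is an eigenvector of $R_Y$. Nikolayevsky and Raki\'c showed that this principle characterises Osserman curvature tensors \cite{NR1}, and extended the result to semisimple tensors in any signature \cite{NR2}. In the older problem, due to Lichnerowicz \cite{L}, one assumes that $M$ is harmonic. This controls the determinant of a solution of the Jacobi equation, and allows the spectrum of $R_v$ to vary.

Harmonic manifolds were known to be flat or locally rank-one symmetric when $n\le4$ \cite{L, Wa}, when $n=5$ \cite{N1}, when the universal cover is compact \cite{Sz}, and when $M$ is compact and has negative curvature \cite{BCG}, no focal points, or a Gromov hyperbolic fundamental group \cite{K}. Heber \cite{H} proved that the Damek--Ricci spaces are the only further simply connected \emph{homogeneous} examples. Without homogeneity the problem was open in every dimension $n \ge 6$; see \cite{KP}. We solve it.

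\begin{theorem}\label{t:main}
A simply connected harmonic manifold is homothetic to a Euclidean space, a rank-one symmetric space or a Damek--Ricci space.
\end{theorem}

The first assertion of the next theorem answers Questions (A) and (B) of \cite{KP}.

\begin{theorem}\label{t:cor}
A noncompact, simply connected, non-flat harmonic manifold has purely exponential volume growth and nonpositive curvature. A harmonic manifold is flat or locally rank-one symmetric if it has finite volume, or if $n\le6$, or if its curvature tensor satisfies the duality principle at one point.
\end{theorem}

The proof runs as follows. We first show that the Jacobi equation has algebraic solutions, and compute $\Theta$. This step builds on the exterior power argument of \cite{N1}, the positivity found by Lempert and Sz\H{o}ke \cite{LS}, Mok's method of continuing holomorphic isometries \cite{Mo}, and a complex form of the symmetry of the density used in \cite{Sz}. Next we show that $M$ converges along every ray to a Damek--Ricci space. If some ray tends to $\infty$ in its limit and $k \ge 2$, the duality principle for the smallest eigenvalue gives an overdetermined system which forces $M$ to equal the limit. Otherwise, as in the work on Osserman's problem, the theory of vector fields on spheres leaves only $k=1$ and $k=3$. We settle these cases by proving that the geometry at infinity is flat, in a setting modelled on \cite{GL, Bi}.

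\section{Proofs of the Theorems}
\label{s:proofs}

Until the final subsection, $M$ is harmonic, simply connected, noncompact and not flat. We use the following facts \cite[Chapter~6]{Be}, \cite{K}. The manifold $M$ has no conjugate points, and is analytic and Einstein with $\mathrm{Ric}\le0$. By Ledger's formulas,
\begin{equation}\label{eq:ledger0}
\tr R(t),\qquad \tr R(t)^2,\qquad \tr\big(32R(t)^3-9R'(t)^2\big)
\end{equation}
are constants determined by $\Theta$. So the curvature and, by the Einstein equation, all its derivatives are bounded in terms of $\Theta$. Any sequence of pointed manifolds of this kind with density $\Theta$ therefore subconverges smoothly to another one.

A \emph{horofunction} $b$ is a limit, up to additive constants, of distance functions from points going to infinity, possibly in a convergent sequence of manifolds. It satisfies $|\nabla b|=1$ and $\Delta b=Q:=\lim_{r\to\infty}\Theta'/\Theta$, so it is analytic and has bounded derivatives. We call the trajectories of $-\nabla b$ the \emph{$b$-lines}. The Busemann function of a $b$-line, suitably normalised, touches $b$ from above, and hence equals $b$ by the maximum principle. Thus one $b$-line determines $b$ up to a constant.

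\subsection{The density}

Fix a geodesic $\gamma$. The complexified space of normal Jacobi fields is symplectic. The fields vanishing at $t$ form a Lagrangian subspace $L(t)$, and $L$ is called the \emph{Jacobi curve}. If $Y$ is an invertible Jacobi tensor with $Y'Y^{-1}$ symmetric, then $L$ is represented in an affine chart by the symmetric matrix $S=\int(Y^TY)^{-1}dt$, and
\begin{equation}\label{eq:det}
\Theta(t-s)=\det Y(t)\,\det Y(s)\,\det\big(S(t)-S(s)\big).
\end{equation}
Lagrangian subspaces with $\im S>0$ are called \emph{positive}. They form the Siegel space.

Let $\Lambda(t)$ be the exterior product of the fields in $L(t)$ whose derivatives at $t$ form the parallel frame. For the induced bilinear form, with the appropriate sign, $(\Lambda(s),\Lambda(t))=\Theta(t-s)$. So the translates of $\Theta$ span a finite-dimensional space, and $\Theta$ is an exponential polynomial \cite{N1}.

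\begin{lemma}\label{l:pick}
The function $\Theta$ has a first zero $2i\tau$ on the positive imaginary axis. The curve $\Lambda$ is algebraic over the field generated by the translates of $\Theta$, and $L$ extends holomorphically, with positive values, to $0<\im t<\tau$. Moreover $K\ge-(\pi/2\tau)^2$.
\end{lemma}
\begin{proof}
For the moment allow $\tau=\infty$. Let $\cW$ be the span of the $\Lambda(s)$, $s\in\br$, let $\cW_0$ be its radical, and let $\mathcal C$ be the cone over the Lagrangian Grassmannian. Suppose $\Lambda_0\in\mathcal C\cap\cW$ is positive. A vector $\eta\in T_{\Lambda_0}\mathcal C$ orthogonal to $\cW$ satisfies $(\eta,\bar\Lambda_0)=0$, and on such vectors the form $(\eta,\bar\eta)$ is definite, up to a constant factor. Hence $T_{\Lambda_0}\mathcal C\cap\cW_0=0$. Consequently, among the functionals $(\Lambda(s),\cdot)$ and the functionals vanishing on $\cW$, we can choose local coordinates $\Psi$ on $\mathcal C$ at $\Lambda_0$. The components of $\Psi(\Lambda(t))$ are translates of $\Theta$ or zero. Since $S'>0$ on $\br$, the subspace $L(t)$ is positive just above the real axis. This proves algebraicity.

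Continue $L$ along a path in the strip. While $L$ is positive, the Siegel metric pulls back to $-\partial\bar\partial\log|\Theta(t-\bar t)|$, which is locally bounded in the strip. By completeness $L$ has a positive limit at the end of the path, and $\Lambda$ converges. The local inverse of $\Psi$ at the limit continues $\Lambda$ further. So $L$ extends to the strip.

Take $Y(0)=I$, $Y'(0)=0$, so that $S=t+\frac13R(0)t^3+\dots$. For $c>0$ with $c\ge\pi/2\tau$, put $\zeta=c^{-1}\tanh ct$. Then $S=\zeta+\frac13(R(0)+c^2)\zeta^3+\dots$ has positive imaginary part for $\im\zeta>0$. The Nevanlinna representation gives $R(0)+c^2\ge0$. If $\tau=\infty$, then $K\ge0$ and $M$ is flat, contrary to our assumption.
\end{proof}

We scale the metric so that $\tau=\pi/2$. Then $K\ge-1$.

\begin{lemma}\label{l:period}
We have $\Theta(r+2\pi i)=\pm\Theta(r)$.
\end{lemma}
\begin{proof}
Choose $\gamma$ with $\dim\cW$ maximal, so that $\cW$ and $\Psi$ vary analytically with the geodesic. The singularities of $\Lambda$, and the points $t$ where $\Psi$ is critical at $\Lambda(t)$, form a discrete set. After a real shift of $t$, it misses $[-i\pi/2,i\pi/2]$. By the implicit function theorem the Jacobi curves of nearby geodesics are holomorphic near this segment, jointly with the geodesic. In polar coordinates at $\gamma(0)$ the metric is $dr^2+S'(r)^{-1}$, with $\det S'=\Theta^{-2}$. So it extends to a holomorphic metric around the complex segment of $\gamma$ joining $q_\pm=\gamma(\pm i\pi/2)$, and has density $\Theta$ there.

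Let $k$ be the order of the zero of $\Theta$ at $i\pi$. The Jacobi fields vanishing at both $q_\pm$ correspond to the kernel of $\im S(i\pi/2)\ge0$. On this kernel $\re S'(i\pi/2)$ is definite, by the Hopf lemma applied to the functions $\im\<Sx,x\>$. So the kernel has dimension $k$, by \eqref{eq:det}. Also, the form $\<J',J'\>=\<S'x,x\>$ at $q_+$ is nondegenerate on these fields $J$. The same holds for nearby real geodesics, and hence for nearby complex ones.

Thus $v\mapsto\exp_{q_-}(i\pi v)$ has constant rank on an open set of unit vectors. Its image is a nondegenerate submanifold $F \ni q_+$ of codimension $k+1\ge2$. By the Gauss lemma and a dimension count, the geodesics from $q_-$ fill an open subset of the unit normal bundle of $F$. The density of the tubes about $F$, in the direction of a unit normal $v$ at $q_+$, is $r^k(1+\sum_{j \ge 1} a_j(v)r^j)$, where $a_j$ is a homogeneous polynomial of degree $j$. For an open set of $v$ it is proportional to $\Theta(i\pi+r)$. As the quadric of unit normals is irreducible, every $a_j$ is constant on it, and so $a_j=0$ for odd $j$. Therefore $\Theta(i\pi-r)=\pm\Theta(i\pi+r)$. Combine this with $\Theta(-r)=\pm\Theta(r)$.
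\end{proof}

It follows that $Q>0$, that $e^{-Qr}\Theta$ is a polynomial in $e^{-r}$, and that all Jacobi curves are algebraic in $w=e^t$. By \cite{K}, such purely exponential growth of $\Theta$ makes the geodesic flow Anosov. In particular, any two $b$-lines approach each other.

We shall use a standard fact about families (cf.\ \cite[Chapter~IX]{BM}). Let $F(x,t)$ be analytic, and algebraic in $w$ for each $x$ in a domain. By Baire's theorem and a Wronskian, $F$ satisfies one polynomial equation in $(w,F)$ with coefficients analytic in $x$. Hence the $x$-derivatives of $F$ are algebraic in $w$. Moreover, over a nonempty open set of $x$ and for large $t$, there is a convergent \emph{Puiseux expansion} $F=\sum_{j\ge j_0}F_j(x)w^{-j/q}$ with analytic coefficients.

\begin{lemma}\label{l:density}
Up to a constant factor, $\Theta=\sinh^p(r/2)\sinh^kr$, where $p+k=n-1$ and $k \ge 1$. Put $D=\mathrm{diag}(\frac12I_p,I_k)$. Along any geodesic, in a suitable parallel frame, $R(t)$ and the Jacobi fields have Puiseux expansions, and $R(t)\to-D^2$ as $t\to\infty$.
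\end{lemma}
\begin{proof}
Let $Y$ be the stable Jacobi tensor, with $\det Y=e^{-Qt}$. Orthonormalise its columns. In the resulting frame $Y$ is triangular and algebraic in $w$. The matrix $-Y'Y^{-1}$ is triangular with bounded symmetric part, so it has a limit $\mathcal D$ with real eigenvalues $d_i$, and $\sum d_i=Q$. In a limit of $(M,\gamma(t))$ we obtain a Jacobi curve with $S'=e^{t\mathcal D}e^{t\mathcal D^T}$. As this curve is algebraic, $\mathcal D$ is diagonalisable and $d_i\ne0$. By \eqref{eq:det}, $\det(S(t)-S(0))$ grows like $e^{2Qt}$, so all $d_i>0$. In an eigenbasis, $S_{ij}=\Sigma_{ij}e^{(d_i+d_j)t}$ with $\Sigma>0$, and
\[
e^{-Qr}\Theta(r)=\mathrm{const}\cdot\det(I-\Sigma^{-1}e^{-r\mathcal D}\Sigma e^{-r\mathcal D}).
\]
Positivity in the strip gives $d_i\le1$. It also gives $\Sigma_{ij}=0$ when $d_j<d_i=1$, because then $\im S_{ii}(i\pi/2)=0$.

Consider the block with $d_i<1$, and let $d_-$ and $d_+$ be its extreme eigenvalues. The logarithm of its determinant is a power series in $e^{-r}$. In the expansion of this logarithm, exponents below $4d_-$ come only from $\tr(\Sigma^{-1}e^{-r\mathcal D}\Sigma e^{-r\mathcal D})$, in which $e^{-2d_\pm r}$ have positive coefficients. So $2d_-=1$. Then $2d_+<4d_-$, and so $2d_+=1$ too. This gives $\Theta$. As $\Sigma$ is block diagonal, $\mathcal D$ is symmetric. Hence the connection matrix of our frame tends to zero, and the passage to a parallel frame preserves Puiseux expansions.
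\end{proof}

Thus $Q=p/2+k$, and the constants \eqref{eq:ledger0} are those of $R=-D^2$. If $p=0$, then $K=-1$; from now on $p>0$. We denote the eigenspaces of $D$ by $\gv$ and $\gz$. The eigenvalues $\kappa_i\ge-1$ of $R(t)$ satisfy $\sum\kappa_i=-k-p/4$ and
\begin{equation}\label{eq:ledger}
\sum(\kappa_i+1)(\kappa_i+\tfrac14)=0,\qquad \sum(\kappa_i+1)(\kappa_i+\tfrac14)^2=\tfrac9{32}|R'|^2 .
\end{equation}
Call a geodesic \emph{standard} if $R'\equiv0$ along it. Then $R=-D^2$ in a parallel frame. If the spectrum of $R(t)$ is close to that of $-D^2$, put $\mu=\sum(\kappa_i+\frac14)^2$, summed over the $p$ eigenvalues near $-\frac14$. Then the sum of $\kappa_i+1$ over the other eigenvalues is $(\frac23+o(1))\mu$, and
\begin{equation}\label{eq:four}
|R'|^2=(4+o(1))\mu .
\end{equation}

\begin{lemma}\label{l:var}
Suppose that geodesics in harmonic manifolds of density $\Theta$ have $R(t)=-D^2+\ve\delta(t)+o(\ve)$, locally in $C^1$, as $\ve\to0^+$. Then the $\gz\gz$-block of $\delta$ is zero. Let $A$ and $B$ be the $\gv\gv$- and $\gv\gz$-blocks of the first variation of $S=\mathrm{diag}(wI_p,\frac12w^2I_k)$.
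\begin{enumerate}[{\rm(a)}]
\item Modulo functions polynomial in $w$ and functions polynomial in $u$,
\begin{equation}\label{eq:lyap}
(w+u)\<A(w),A(u)\>+4\<B(w),B(u)\>\equiv0.
\end{equation}
\item If $\delta$ is a finite sum of real exponentials, then $\delta=A^+e^{-2t}+A^-e^{2t}+\delta_0$. Here $A^\pm$ are constant $\gv\gv$-blocks with $\<A^+,A^-\>=0$, and $\delta_0$ is a constant mixed block.
\item Along every nonstandard geodesic of $M$ we have $R=-D^2+A^+e^{-2t}+o(e^{-2t})$ as $t\to\infty$, where $A^+$ is a nonzero $\gv\gv$-block.
\end{enumerate}
\end{lemma}
\begin{proof}
Both diagonal blocks of $\delta$ are traceless by \eqref{eq:ledger0}. The $\gz\gz$-block is nonnegative, so it vanishes. After a symplectic change of chart, the $\gz\gz$-block of the first variation of $S$ vanishes as well. Such changes add to $A$ and $B$ arbitrary polynomials of degree at most $2$ and $3$ respectively.

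(a) Put $I+\mathcal X=(S_0(w)-S_0(u))^{-1}(S_\ve(w)-S_\ve(u))$. By \eqref{eq:det},
\[
\tr\mathcal X-\tfrac12\tr\mathcal X^2=f_\ve(w)+f_\ve(u)+O(\ve^3).
\]
Multiply by $(w-u)^2(w+u)$. The terms $\tr\mathcal X$ and $f_\ve$ become sums of polynomials of degree at most three in one of the variables, and such sums form a closed space. The term $\ve^{-2}\tr\mathcal X^2$ tends to $(w+u)|A(w)-A(u)|^2+4|B(w)-B(u)|^2$. This gives \eqref{eq:lyap}.

(b) Let $F$ be the space of real functions modulo polynomials, and let $F_0\subset F$ be spanned by the entries of $A$. Read \eqref{eq:lyap} in $F\otimes F$. Projecting both factors to $F/F_0$ shows that the entries of $B$ lie in $F_0$. Projecting one factor then shows that $wF_0\subset F_0$. So $A$ and $B$ are rational. Being exponential polynomials in $t$, they are Laurent polynomials. Let $j$ be the order of the pole of $A$ at $0$; the pole of $B$ has order at most $j$. If $j\ge1$, the coefficient of $(wu)^{-j}$ shows that $B$ has no term $w^{-j}$. If $j\ge2$, the coefficient of $w^{1-j}u^{-j}$ then shows the same for $A$, which is absurd. Hence $wA$ and $B$ are polynomials.

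A term $w^m$ of $A$ contributes a multiple of $e^{(m-1)t}$ to $\delta$, and a term $w^m$ of $B$ contributes a multiple of $e^{(m-3/2)t}$. Changes of chart contribute nothing, and a rotation of the frame contributes $\delta_0$. So the non-growing part of $\delta$ is $A^+e^{-2t}+\delta_0$. Reversing $t$ gives the growing part. Orthogonality follows from \eqref{eq:four}.

(c) Apply (b) to the translates $R(t+s)$, $s\to\infty$. Then $\delta$ is the first nonconstant term of the Puiseux expansion.
\end{proof}

\subsection{Limits along rays}

In a Damek--Ricci space put $H=\partial_t$ and $\ga=\br H$. We use left-invariant orthonormal frames. The plane spanned by orthonormal vectors $sH+V+z$ and $U+z'$, where $U,V\in\gv$ and $z,z'\in\gz$, has curvature \cite[Section~4.2]{BTV}
\begin{equation}\label{eq:sec}
K=-\tfrac14-\tfrac34\big(|sz'-\omega(V,U)|^2+\<z,z'\>^2+|z|^2|z'|^2+2\<J_{z'}U,J_zV\>\big).
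\end{equation}

We also note that \emph{a metric \eqref{eq:dr} with $K\ge-1$ and $\mathrm{Ric}=-k-p/4$ is Damek--Ricci}. Indeed, $K(U,V)=-\frac14-\frac34|\omega(U,V)|^2$ for orthonormal $U,V$, so $J_z$ has operator norm at most $1$ for unit $z$. On the other hand $\mathrm{Ric}(z,z)=-Q-\frac14\tr J_z^2$ gives $\tr J_z^2=-p$.

\begin{proposition}\label{p:limit}
For every ray $\gamma$ in $M$, the pointed manifolds $(M,\gamma(t))$ converge to a Damek--Ricci space, and $\gamma$ converges to a vertical geodesic, traversed in one of its two directions.
\end{proposition}
\begin{proof}
Let $b$ be the horofunction of $\gamma$. We may replace $\gamma$ by any $b$-line, so we assume that the metric has a Puiseux expansion in horospherical coordinates around $\gamma$. The components of all $\nabla^jR$ in a parallel frame are then bounded Puiseux series with a common $q$, and so converge. Replace $M$ by the limit. Now $\gamma$ is standard, and there is a one-parameter group of isometries inducing parallel transport along it.

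\emph{Step 1: horospherical coordinates.} Write $g=dt^2+g_t$ with $t=-b$, and let $\mathcal N$ be the space of $b$-lines near $\gamma$. The isometries act on $\mathcal N$ as a contraction with linear part $e^{-tD}$. Parallel transport along the $b$-lines is an analytic cocycle over it, trivial at the fixed point. So there is an invariant analytic orthonormal frame $e_i$ of the horospheres which is parallel along the $b$-lines.

By Lemma~\ref{l:var}(c) and the Riccati equation, the shape operator in this frame is $D+O(e^{-2t})$ on each line. In Poincar\'e--Dulac coordinates on $\mathcal N$, the remainder therefore has no Taylor terms of weight less than $2$, and the estimate is locally uniform up to a power of $t$. So $E_i=\lim e^{-d_it}e_i$ is an analytic frame on $\mathcal N$, where $d_i\in\{\frac12,1\}$. Its structure functions $c_{ij}^l$ are homogeneous of weight $d_l-d_i-d_j\le0$, so they are constant for weight $0$ and vanish otherwise. Thus $\mathcal N$ is locally a two-step nilpotent group with some bracket $\omega$, and the contraction is $(e^{-t/2}X,e^{-t}Z)$. In the frame $E_i$,
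\begin{equation}\label{eq:horo}
S'=g_t^{-1}=e^{tD}\big(I+e^{-2t}\mathbf A+O(e^{-5t/2})\big)e^{tD}.
\end{equation}
The middle factor is a power series in $e^{-t/2}X$ and $e^{-t}Z$. The matrix $\mathbf A$ is a $\gv\gv$-block, and $3\mathbf A=\lim e^{2t}(R+D^2)$. We have $\mathbf A=\mathbf A_2+\mathbf A_3+\mathbf A_4$, with terms of the types $Z^2$, $X^2Z$ and $X^4$. If $\mathbf A=0$, then all $b$-lines are standard and $g$ has the form \eqref{eq:dr} with $t$ reversed, so $M$ is Damek--Ricci. The construction applies to both ends of $\gamma$. It remains to prove that $\mathbf A=0$ for one of them.

\emph{Step 2: absence of logarithms.} Regard $S'$ and $S=\int_{t_0}^tS'$ as quadratic functions on $T^*\mathcal N$. Geodesics parametrised by $t$ have Hamiltonian $1-\sqrt{1-S'}$. Up to terms cubic in the momentum, a coordinate $x$ on $\mathcal N$ evolves as
\[
x+\tfrac12\{x,S\}+\tfrac18\{\{x,S\},S\}+\tfrac18\{x,C\},\qquad C=\int_{t_0}^t\{S',S\}\,dt.
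\]
To first order in the momentum, $t$ is arclength. So the first variation of the Jacobi curve is a multiple of the fibre Hessian of $C$, plus a polynomial in derivatives of $S$. Hence $C$ is algebraic in $w$. Writing $S=\sum S_jw^j$, we find that the constant term $2\{S_1,S_{-1}\}+4\{S_2,S_{-2}\}$ of $\{S',S\}$ is zero.

The second bracket vanishes on covectors annihilating $\gz$. There the equation says that, for $Y\in\gv$, the function $\<\mathbf AY,Y\>$ is constant on the lines $(X+sY,Z+\frac s2\omega(X,Y))$. Let $\partial_Y$ be the derivative in $X$ in the direction $Y$. It is a nilpotent generator of the action of $\mathrm{SL}_2$ on pairs $(X,Y)$. Suppose $\mathbf A_2=0$. Then $\partial_Y\<\mathbf A_3Y,Y\>=0$. So $\<\mathbf A_3Y,Y\>$ is $\mathrm{SL}_2$-invariant, and equals $W_Z(X,Y,Y,X)$ for an algebraic curvature tensor $W_Z$ linear in $Z$. The remaining terms give
\[
\tfrac12W_{\omega(X,Y)}(X,Y,Y,X)+\partial_Y\<\mathbf A_4Y,Y\>=0.
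\]
The image of $\partial_Y$ contains no nonzero invariant, and $\partial_Y$ is injective in bidegree $(4,2)$. Therefore $\mathbf A_2=0$ implies
\begin{equation}\label{eq:syz}
\mathbf A_4=0,\qquad W_{\omega(X,Y)}(X,Y,Y,X)=0.
\end{equation}

\emph{Step 3: comparison of the two ends.} Expand $R'$ on the space of geodesics near $\gamma$, and let $d$ be the degree of its first nonzero term. This term is a polynomial in a Jacobi field $J=J_++J_-$, where $J_\pm$ decays as $t\to\pm\infty$. By invariance it is a sum of exponentials in $t$. By \eqref{eq:four}, Lemma~\ref{l:var}(b) applies to it, so only the exponents $\mp2$ occur. Hence $d\ge2$. For $d\le3$ the coefficient $A^\pm$ depends only on $J_\pm$, and is a nonzero multiple of the term $\mathbf A_d$ of the corresponding end. Every value of $A^+$ is then orthogonal to every value of $A^-$. For the geodesic through $\gamma(0)$ with velocity $v$ near $\dot\gamma(0)$, the sum $A^++A^-$ is the leading term of $R_v+\frac14$ on the spectral subspace near $\gv$.

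By \eqref{eq:horo}, the curvature tensor at $\gamma(0)$ differs from that of \eqref{eq:dr} only through $\mathbf A_2$. So all planes in $\br\dot\gamma(0)\oplus\gz$ have curvature $-1$. For $v$ in this subspace, \eqref{eq:ledger0} forces the other $p$ eigenvalues of $R_v$ to equal $-\frac14$. If $d=2$, this gives $A^++A^-=0$, and so $A^\pm=0$, a contradiction. Thus $\mathbf A_2=0$ at both ends. The curvature tensor at $\gamma(0)$ is that of \eqref{eq:dr}, whence $J_z^2=-|z|^2$. If $d>3$ we are done, so let $d=3$.

Apply \eqref{eq:sec} for small $V$ and $z$, on the orthogonal complement of the $R_v$-invariant subspace spanned by $H,z,V,J_zV$. Eliminating $z'$ shows that $A^++A^-$ is a constant multiple of the operator $\cK(V,z)$ which is linear in $z$ and is given, for unit $z$, by
\[
\<\cK(V,z)U,U\>=\sum\nolimits_c\<J_cV,U\>\<J_cJ_zV,U\>.
\]
Here and below $c$ runs over an orthonormal basis of $z^\perp\subset\gz$. So $A^+$ is proportional to the image of $\cK$ under a fixed orthogonal projection.

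\emph{Step 4: one of $A^\pm$ vanishes.} Fix a unit $z$ and use types relative to $J_z$. Since $\cK(J_zV,z)=-\cK(V,z)$, the form $W_z(X,Y,Y,X)$ has no $(1,1)$-part in $X$. By the curvature symmetries, $W_z$ has type $(4,0)+(0,4)$. In particular,
\begin{equation}\label{eq:type}
W_z(J_z\cdot,\cdot,\cdot,\cdot)=W_z(\cdot,J_z\cdot,\cdot,\cdot)\qquad\text{for all }z .
\end{equation}
Let $X,Y$ have type $(1,0)$ and let $U$ have type $(0,1)$. Put $\sigma=\omega(X,Y)\perp z$ and $F=W_z(X,Y,Y,X)$. Differentiating \eqref{eq:syz} in $X$ along $U$, and polarising \eqref{eq:type} in $z$, we get respectively
\[
2W_\sigma(U,Y,Y,X)=i\<U,Y\>F,\qquad 2iW_\sigma(U,Y,Y,X)=W_z(J_\sigma U,Y,Y,X).
\]
Take $U=J_\sigma X_1$ with $X_1$ of type $(1,0)$. Then
\[
\<\sigma,\omega(X_1,Y)\>F=\<\sigma,\sigma\>W_z(X_1,Y,Y,X),
\]
that is, $F\,\partial_{X_1}\<\sigma,\sigma\>=\<\sigma,\sigma\>\,\partial_{X_1}F$.

Now $\<\cK(V,z)U,U\>=-2\im\<\sigma,\sigma\>$, where $\sigma$ is evaluated on the $(1,0)$-parts of the real vectors $V,U$. If $\<\sigma,\sigma\>\equiv0$, then $A^\pm(\cdot,z)=0$. Otherwise $F=\lambda\<\sigma,\sigma\>$, with $\lambda$ independent of $X$ and, by symmetry, of $Y$. If $\lambda\ne0$, the values of $A^+(\cdot,z)$ and of $\cK(\cdot,z)$ have the same span. The values of $A^-(\cdot,z)$ lie in this span and are orthogonal to it. So for every $z$ one of $A^\pm(\cdot,z)$ vanishes. By linearity in $z$, one of $A^\pm$ is zero.
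\end{proof}

Call a ray \emph{special} if its limit tends to $\infty$. We include here all rays whose limit space is symmetric.

\subsection{Special rays}

Let $M_0$ be a Damek--Ricci space with curvature tensor $R_0$. For unit $z\in\gz$, extend $J_z$ to a complex structure on $\ga\oplus\br z\oplus\gv$ by $z\mapsto H\mapsto-z$. We call its invariant planes \emph{complex lines}. For orthonormal $z,z'\in\gz$ and $V\in\gv$, let $\Pi_s$ be the plane spanned by $z+sV$ and $z'-sJ_{z'}J_zV$.

\begin{lemma}\label{l:dual}
Let $R=R_0+O(\ve)$ be the curvature tensor at a point of a harmonic manifold with the density of $M_0$. Then $K+1=O(\ve^2)$ on complex lines and on planes in $\ga\oplus\gz$, and $\frac{d}{ds}K(\Pi_s)|_{s=0}=O(\ve^{3/2})$.
\end{lemma}
\begin{proof}
By \eqref{eq:sec}, for $v$ in $\ga\oplus\gz$ or in $\ga\oplus\gv$, the Jacobi operator of $R_0$ has the spectrum of $-D^2$. By \eqref{eq:ledger0}, the trace of $R_v+1\ge0$ over its $(-1)$-eigenspace is $O(\ve^2)$. For $v=sH+V$ this eigenspace consists of the vectors $sz-J_zV$. Every complex line contains such a $v$, and the first claim follows. (This is the duality principle for the smallest eigenvalue: the estimate belongs to the plane, whichever of its vectors we take as $v$.) By \eqref{eq:sec} again, $K(\Pi_s)+1=O(s^4)$ for $R_0$. The second claim follows from $K(\Pi_s)\ge-1$ at $s=\pm\sqrt\ve$.
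\end{proof}

Call a variation $h$ of $g_0$ \emph{admissible} if it satisfies the linearised Einstein equation and the first variations of all the quantities in Lemma~\ref{l:dual} vanish. Lie derivatives of $g_0$ are admissible, and we call them \emph{trivial}.

\begin{lemma}\label{l:finite}
Let $k\ge2$. The admissible formal power series $h$ at a point of $M_0$, modulo trivial ones, form a finite-dimensional space.
\end{lemma}
\begin{proof}
Consider the constant coefficient system on a curvature tensor field which consists of the second Bianchi identity and the pointwise conditions of admissibility. We show that its symbol is injective at every complex covector $\nu\ne0$. Its polynomial solutions then have bounded degree, by the Nullstellensatz. So an admissible $h$ which vanishes to high order can be removed term by term by Lie derivatives.

An element of the kernel of the symbol has sectional curvatures $h_0(m,m)$, where $m=\nu(x)y-\nu(y)x$ for the plane $x\wedge y$, and $h_0$ is a symmetric form. We must show that $h_0=0$ on $\ker\nu$. As $k\ge2$, for generic $z$ the covector $\nu$ is nonzero on both eigenspaces of the extended $J_z$. The vectors $m$ of the complexified complex lines are then dense in $\ker\nu\cap(\ga\oplus\br z\oplus\gv)^\bc$. If $\nu\ne0$ on $\ga\oplus\gv$, these subspaces are Zariski dense in $\ker\nu$, and we are done.

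Otherwise $h_0=0$ on $\ga\oplus\gv$, and the planes in $\ga\oplus\gz$ give $h_0=0$ on $\ker\nu\cap(\ga\oplus\gz)^\bc$. The planes $\Pi_s$ give
\[
h_0\big(\nu(z)z'-\nu(z')z,\ \nu(z)J_{z'}J_zV+\nu(z')V\big)=0.
\]
This kills the remaining components, unless $\nu(z)^2+\nu(z')^2=0$ for all orthonormal $z,z'$. In that case $k=2$, and the null vector $\nu^\sharp$ spans $\ker\nu\cap\gz^\bc$. The Einstein equation then gives $h_0(\nu^\sharp,\gv)=0$.
\end{proof}

\begin{lemma}\label{l:inv}
Let $h$ be admissible and $N$-invariant, with $h(H,\cdot)=0$. Suppose that, in the orthonormal frame, its $\gv\gv$-block $A$ and its $\gz\gz$-block $C$ are proportional to $e^{-\alpha t}$, where $0\ne\alpha<Q$. Then $A=0$ and $C=0$. The mixed block is $B_1e^{t/2}+B_2e^{-(Q+1/2)t}$, and its first term is trivial.
\end{lemma}
\begin{proof}
The mixed block $B$ decouples, by the symmetry $X\mapsto-X$. It comes from adding $\beta(t)\,dX$ to $dZ$, where $\beta=e^{-t/2}B$. The mixed Einstein equation is the Maxwell equation $(e^{(Q+1)t}\beta')'=0$, and constant $\beta$ is trivial.

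For unit $V$ and $z$ put $m=A(V,V)+A(J_zV,J_zV)$. The shape operator of the level sets of $t$ varies by $\frac12h'$. The Riccati and Gauss equations for $K(H,z)$, $K(V,J_zV)$ and $\mathrm{Ric}(H,H)$ give
\[
C''+2C'=0,\qquad m'=3(m-C(z,z)),\qquad \tr(A''+A')=0.
\]
If $C\ne0$, then $\alpha=2$, $\tr A=0$ and $m=\frac35C(z,z)$. Averaging over $V$ gives a contradiction. So $C=0$, and $m=0$ unless $\alpha=-3$. In either case $\tr A=0$. The Einstein equation on $\gv$ now reads
\[
\alpha(\alpha-Q)A=\sum\nolimits_{a=1}^k(A-J_aAJ_a).
\]
If $m=0$, the right-hand side vanishes. If $\alpha=-3$, then $\alpha(\alpha-Q)>2k$. So $A=0$.
\end{proof}

\begin{proposition}\label{p:special}
If $k\ge2$ and $M$ has a special ray, then $M$ is Damek--Ricci, and all geodesics asymptotic to this ray are standard.
\end{proposition}
\begin{proof}
Choose the ray $\gamma$ as in Proposition~\ref{p:limit}, with limit $M_0$. Let $g^s$ be the metric in normal coordinates at $\gamma(s)$. We define these by the parallel frame, corrected by a rotation tending to $I$, so that a high jet of $g^s$ lies in a slice to the $\mathrm O(n)$-orbit of the jet of $g_0$. The Taylor coefficients of $g^s$ are Puiseux series with a common $q$. If they are constant, then $M=M_0$, the ray tends to $\infty$, and we are done.

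Otherwise $g^s=g_0+e^{\alpha s}h+o(e^{\alpha s})$ coefficientwise, where $\alpha<0$. By the choice of frame, $h$ is not trivial. It is admissible. To see this, apply Lemma~\ref{l:dual} on the ball of radius $e^{-\eta s}$, on which high Taylor remainders are negligible. The Taylor coefficients of order $j$ of the quantities in that lemma are $O(e^{(3\alpha/2+j\eta)s})$, and $\eta>0$ is arbitrary.

Say that a tensor has \emph{weight} $\alpha$ if the isometry $(t+s,e^{-s/2}X,e^{-s}Z)$ pulls it back to $e^{-\alpha s}$ times itself. The derivative $\partial_sg^s$ is the Lie derivative of $g^s$ along a field which tends to the generator of the translations towards $\infty$. So the class of $h$ has weight $\alpha$. The Killing fields generating $N$ lower weights by $\frac12$ or $1$. By Lemma~\ref{l:finite}, applying them repeatedly yields a nontrivial $N$-invariant class, again denoted $h$, of some weight $\alpha<0$.

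Choose a representative with $h(H,\cdot)=0$. The vector fields which preserve this condition are determined by a function and a vector field on $N$. They are graded by weights $\ge-1$. Those of weight $-1$ are Killing, and those of weight $-\frac12$ produce the tensors $B_1e^{t/2}$ of Lemma~\ref{l:inv}. So we may assume that $h$ itself has weight $\alpha$, except for a possible term $B_1te^{t/2}$ when $\alpha=-\frac12$. Its derivatives along the generators of $N$ are trivial and have weight less than $-\frac12$, so they vanish. By Lemma~\ref{l:inv}, $h$ is trivial, a contradiction.
\end{proof}

\subsection{The geometry at infinity}

\begin{proposition}\label{p:13}
Suppose that either $k=1$ and $n>4$, or $k=3$, $n>12$ and all limits along rays are nonsymmetric. Then $M$ is Damek--Ricci.
\end{proposition}
\begin{proof}
\emph{Step 1: the expansion.} Write $g=dt^2+g_t$ in polar coordinates, over a small open set $\Omega$ of directions on which Puiseux expansions exist. By Lemma~\ref{l:var}(c) and the Riccati equation, $g_t$ has an orthonormal coframe
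\begin{equation}\label{eq:bdry}
\big(I+e^{-t}\Phi+O(e^{-3t/2})\big)\,e^{tD}\theta .
\end{equation}
Here $\theta$ is an analytic coframe on $\Omega$, and $\Phi$ is a $\gv\gv$-block. This gives a splitting $T\Omega=\gv\oplus\gz$ with metrics on both summands. Let $\omega$ be the $\gz$-component of the bracket on $\gv$. A structure function $c_{ij}^l$ of $\theta$ enters the curvature with the factor $e^{(d_l-d_i-d_j)t}$. So the limit along each ray is \eqref{eq:dr}, and $J_z^2=-|z|^2$.

For $X\in\gv$, define $\nabla_X$ on $\gz$ by $\nabla_Xz=[X,z]_\gz$. On $\gv$ let it be the metric connection with $\nabla_XY-\nabla_YX=[X,Y]_\gv$. Write $R=R_0+e^{-t/2}R_1+O(e^{-t})$. Then $R_1(\cdot,H,H,\cdot)=0$, so Lemma~\ref{l:dual}, applied to complex lines near $H\wedge z$, gives $R_1(V,z,z,H)=0$. By the Codazzi equation this component is $\pm\frac12\<[V,z],z\>$ for a unit field $z$. So $\nabla$ is metric on $\gz$.

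The only remaining invariant of order $e^{-t/2}$ is
\[
T_z(X;Y,W)=\<(\nabla_XJ)_zY,W\>.
\]
It is skew in $Y,W$, and its cyclic sum vanishes by the Jacobi identity. As in almost K\"ahler geometry, $J_z$ can therefore be moved freely among the three arguments of $T_z$. In other words, $T_z$ has type $(3,0)+(0,3)$.

For any analytic function $f$ on $\Omega$, the equation $|d(t+\varphi)|=1$ has a solution with $\varphi\to f$. This follows from the Cauchy--Kovalevskaya theorem in the variable $e^{-t/q}$. All our arguments apply equally to $t+\varphi$. This \emph{change of scale} preserves the distribution $\gv$ and multiplies its metric by $e^{-f}$. The new $\gz$ and $\nabla$ at a point depend only on $df|_\gv$ there. They thus make sense for any section of $\gv^*$ in place of $df$, and we call them a \emph{Weyl structure}.

\emph{Step 2: the form of $T$ for $k=3$.} Here $\gv=\gv_+\oplus\gv_-$, according to the sign of $J_1J_2J_3$. Put $\dim\gv_\pm=4l_\pm$. We may assume $l_+\ge2$ and $l_-\ge1$. Write $\gv_\pm^\bc=\bc^2\otimes E_\pm$ and $\gz^\bc=S^2\bc^2$, so that $J_z$ acts on $\bc^2$ as $\pm z$. For $z=u\cdot u'$ the eigenspaces of $J_z$ are $u\otimes E_++u'\otimes E_-$ and $u'\otimes E_++u\otimes E_-$.

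Take two arguments $x\otimes e$ and $x'\otimes e'$ of $T$ in the same summand, and a third argument $y\otimes f$. Since $T_{u\cdot u'}$ vanishes when $(x,x')=(u,u')$, we have $T_z=\<z\times(x\cdot x'),q(y)\>$ for some linear map $q:\bc^2\to\gz^\bc$. If the third argument is in the same summand, the type condition gives $\<u\cdot u,q(u')\>=0$, so $q=0$. Otherwise it gives $\<u\cdot u,q(u)\>=0$, so $q(y)=y\cdot\psi$ with $\psi\in\bc^2$. Thus $T$ vanishes on each of $\gv_\pm$, and is determined by
\begin{equation}\label{eq:T}
T_z(x\otimes e;x'\otimes e',y\otimes f)=\<z\times(x\cdot x'),\,y\cdot\psi^\pm(e,e',f)\>,
\end{equation}
where $e,e'\in E_\pm$ and $f\in E_\mp$.

\emph{Step 3: a quadratic identity for $T$.} Near a point at large height, the metric is a perturbation of $g_0$ of size $\ve=\frac16e^{-t/2}$. Up to $O(\ve^2)$ and a change of coordinates, it depends only on $T$. Reversing the sign of $Z$, we obtain it by using the form $dZ+\frac12\omega(X,dX)+2\ve T(X;X,dX)$ in \eqref{eq:dr}. To first order, the Busemann function of the boundary point $(X_0,Z_0)$ is then given by
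\begin{gather*}
e^{b}=e^t(\chi^2+|\zeta|^2),\qquad \chi=e^{-t}+\tfrac14|X-X_0|^2,\\
\zeta=Z-Z_0+\tfrac12\omega(X_0,X)+\ve T(X_0+X;X_0,X).
\end{gather*}
For $\ve=0$ this is the usual formula. The variation of length along a geodesic with $Z$-momentum $z$ is the integral of $2T_z(X;X,dX)$. The geodesic projects to an affine $J_z$-line of $\gv$, on which this form is closed, so we may integrate over the chord. This gives the last term of $\zeta$.

By Jacobi's theorem, geodesics are obtained by fixing the first derivatives of $b$ in $(X_0,Z_0)$ at $0$. Their Jacobi curve $S$ is the Hessian of $b$ in these variables, with $w=e^{-b}$. Fix the derivatives to be $(-P,-2z)$, where $|z|=1$, and where $P$ lies in $\gv_+$ or $\gv_-$ if $k=3$. Let $\gw\subset\gv$ be the orthogonal complement of $\br P+J_\gz P$. Denote the $(1,0)$- and $(0,1)$-parts relative to $J_z$ by $'$ and $''$. Put $\vs=w+\frac14|P|^2+i$ and $\bar\vs=\vs-2i$. Then $(\chi^2+|\zeta|^2)^{-1}=\vs\bar\vs$, and the position in $\gv$ is $X+\ve\xi$, where
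\[
X=P'/\vs+P''/\bar\vs,\qquad \vs\xi'+\bar\vs\xi''=-2(\nabla_XJ)_zX\in\gw .
\]
For $\ve=0$ we find $S(y,y)=w|y_\gv+J_{y_\gz}P|^2+2w^2|y_\gz|^2+\mathrm{const}$. So the $\gv$-directions of Lemma~\ref{l:var} are the vectors $y\in\gv$. The unit $\gz$-directions are $y=\frac12(z_1-J_{z_1}P)$, where $z_1\in\gz$ is a unit vector.

The first variation of $S$ vanishes on $\gw^\perp\times\gw^\perp$. For $W\in\gw$ it is
\begin{equation}\label{eq:dS}
2\vs\bar\vs\,\<\ell,m\>+2T_z(y_\gv;W,X)+2T_z(W;y_\gv,X).
\end{equation}
Here $\ell$ is the derivative of $(\chi,\zeta)$ along $y$, and $m$ is the variation of its derivative along $W$:
\[
\ell=\big(-\tfrac12\<X,y\>,\ \tfrac12\omega(y_\gv,X)-y_\gz\big),\qquad
m=\big(-\tfrac12\<\xi,W\>,\ \tfrac12\omega(W,\xi)-T(X;X,W)\big).
\]
We examine the pole $\vs=0$. Put $t_z=T_z(P';P',W')$ and $t_c=T_c(P';P',W')$. For the components $\ell^\pm=\ell_\chi\pm i\ell_z$ and $m^\pm=m_\chi\pm im_z$ we have
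\begin{align*}
\ell^+&=-iy_z-\<y,P''\>/\bar\vs, & m^-&=it_z/\vs^2+O(1/\vs),\\
\ell^-&=iy_z-\<y,P'\>/\vs, & m^+&=-it_z/(\vs\bar\vs)+O(1).
\end{align*}
The polarised type condition gives $2iT_c(P';P',W'')=T_z(P';P',J_cW'')$, and hence $m_c=-t_c/\vs^2+O(1/\vs)$.

For $k=3$ write $P'=u\otimes e$. By \eqref{eq:T}, both $t_c$ and $J_cP'$ depend on $c$ through the factor $\<c,u\cdot u\>$, and $\sum_c\<c,u\cdot u\>^2=0$. Therefore
\begin{equation}\label{eq:null}
\sum\nolimits_ct_c\,J_cP'=0.
\end{equation}
It follows that the pole of \eqref{eq:dS} is simple. Put
\[
\cA(y,W)=2T_z(y;W,P')+2T_z(W;y,P').
\]
As $P\to0$, the residue of the block $A$ is $\cA+O(|P|^3)$. The residue $\cB$ of the block $B$ is given, up to $O(|P|^4)$, by
\[
\cB(z,W)=-it_z-\tfrac12\cA(J_zP,W)=0,\qquad \cB(c,W)=-2it_c-\tfrac12\cA(J_cP,W).
\]
In \eqref{eq:lyap} take the residue in $w$ at $-\frac14|P|^2-i$ and in $u$ at the conjugate point. The terms of order $|P|^4$ give $|P|^2|\cA|^2=8|\cB|^2$, with Hermitian norms. The cross terms in $|\cB|^2$ vanish by \eqref{eq:null}, and the terms $\cA(J_cP,W)$ on the two sides cancel. Since $\cA(P,W)=-2t_z$ and $\cA(J_zP,W)=-2it_z$, what remains is
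\begin{equation}\label{eq:quad}
|P|^2\,\big|\cA|_{\gw\times\gw}\big|^2+16|t_z|^2=32\sum\nolimits_c|t_c|^2,
\end{equation}
where $t_z$ and $t_c$ are regarded as linear forms in $W$.

\emph{Step 4: removing $T$.} If $k=1$, then \eqref{eq:quad} gives $t_z=0$. So $T$ is totally skew, and its vanishing cyclic sum gives $T=0$.

Let $k=3$, and let $u,\bar u$ be a unitary basis of $\bc^2$ with $P'=u\otimes e$. Write $\psi^\pm(e,e,f)=\psi_0\bar u+\psi_1u$. We normalise so that $u\cdot\bar u$ is a unit multiple of $z$ and $|u\cdot u|^2=2$. For $W'=\bar u\otimes f$, formula \eqref{eq:T} gives $|t_z|^2=4|\psi_0|^2$ and $\sum_c|t_c|^2=2|\psi_1|^2$. So the first term of \eqref{eq:quad} is $64\sum_f(|\psi_1|^2-|\psi_0|^2)$. This changes sign when we replace $z$ by $-z$ and $P'$ by $\bar u\otimes e$. Hence $\cA=0$ on $\gw\times\gw$.

Taking both arguments in the summand which does not contain $P$, we see that $\psi^\pm$ are skew in $e,e'$. Now take one argument $y$ in the summand of $P$ and the other, $W$, in the opposite summand. By the cyclic identity, $\cA(y,W)=-6T_z(y;P',W)$. So $\psi^\pm(e,e',f)=0$ whenever $e$ and $e'$ are orthogonal for the symplectic form of $E_\pm$, and $\psi^\pm(\cdot,\cdot,f)$ is a multiple of this form. Thus $T$ lies in a fixed space of dimension at most $p$.

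The mean curvature vectors of $\gv_+$ and $\gv_-$ in $\gv$ depend linearly on $T$, and a change of scale makes them arbitrary at a given point. So they determine $T$, and there is a unique Weyl structure with $T=0$.

\emph{Step 5: the curvature for $k=3$.} Extend the connection of this Weyl structure to all directions so that it preserves the splitting, $\omega$ and the conformal class. Its curvature $\tilde R$ takes values in $\br\oplus\gsp(1)\oplus\gsp(l_+)\oplus\gsp(l_-)$. Denote its torsion on $(z,X)$ by $-\tau_zX\in\gv$. Let $V,V'\in\gv_+$ and $W,W'\in\gv_-$. The first Bianchi identity says that $\cR(X,Y)=\tilde R(X,Y)-\tau_{\omega(X,Y)}$ has zero cyclic sum on $\gv$, and that
\begin{equation}\label{eq:B2}
\tilde R(W,V)z=\omega(\tau_zW,V)-\omega(\tau_zV,W).
\end{equation}

We first show that $\tilde R(V,W)=0$. Fix $W$, and put $\Gamma(V)=\tilde R(W,V)|_{\gv_+}$. Then $\Gamma(V)V'-\Gamma(V')V=(\tau_{\omega(V,V')}W)_+$. Identify $\gv_+$ with $\mathbb H^{l_+}$, so that $\omega(V,V')=\im V^*V'$. The solutions are
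\begin{equation}\label{eq:Gamma}
\Gamma(V)V'=(Va^*-aV^*)V'+V'a^*V,\qquad(\tau_zW)_+=-2az,\qquad a\in\mathbb H^{l_+}.
\end{equation}
Indeed, take independent, symplectically orthogonal $e,e'\in E_+$. The equation for $u\otimes e$ and $u\otimes e'$ shows that the $\gsp(1)$-part of $\Gamma(u\otimes e)$ preserves $\bc u$. This leaves $4l_+$ parameters, so after subtracting \eqref{eq:Gamma} that part is zero. The equation for $u\otimes e$ and $u'\otimes e'$ then gives $\Gamma(u\otimes e)e'=0$. So $\Gamma(u\otimes e)$ is a multiple of $e\cdot e\in\gsp(E_+)$, and vanishes by linearity in $e$.

For \eqref{eq:Gamma} we have $\Gamma(V)z=\omega(\tau_zW,V)$. By \eqref{eq:B2}, $(\tau_zV)_-=0$. So $\tilde R(V,W)W'$ is symmetric in $W,W'$, and therefore equals $\<a',W\>W'+\<a',W'\>W-\<W,W'\>a'$ for some $a'$. Let $s(V,W)$ be the scalar part of $\tilde R(V,W)$. Computing the $\gsp(1)$-part on $\gv_+$ and on $\gv_-$ gives $s(J_zV,W)=\pm\frac1{2l_-}s(V,J_zW)$. Hence $s=0$. So $\tilde R(V,W)=0$, and $\tau_z$ preserves $\gv_\pm$.

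The cyclic identity now shows that $\cR=\cR^+\oplus\cR^-$, where $\cR^\pm$ is supported on $\gv_\pm$. It also shows that $\tau_z|_{\gv_\pm}$ lies in $\br\oplus\gsp(1)\oplus\gsp(l_\pm)$. Let $\lambda_\pm(z)$ be its component in $\br\oplus\gsp(1)$. The corresponding component of $\cR^\pm$ is $\pm(\lambda_--\lambda_+)\circ\omega$. The scalar part of $\cR^+$ has zero wedge product with the fundamental $4$-form, and so vanishes, as $l_+\ge2$. By \cite{Sa}, $\cR^+$ is $\kappa$ times the curvature tensor of $\mathbb HP^{l_+}$, plus a tensor with values in $\gsp(l_+)$. The form $\omega$ has opposite signs on $\gv_+$ and $\gv_-$ relative to the quaternionic structure. So $\cR^-$ has the same form, with the same $\kappa$.

As the scalar parts of $\lambda_\pm$ agree, we can change $\nabla_z$ by scalars so that $\tilde R$ has no scalar part on $\gv\times\gv$. The second Bianchi identity, applied to two vectors of one summand and a vector of the other, and then to two vectors of $\gv$ and one of $\gz$, shows that the scalar part vanishes entirely. So our Weyl structure comes from a scale.

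\emph{Step 6: flatness.} In both cases we now have a scale with $T=0$, so $R=R_0+O(e^{-t})$. Consider the coefficient of $e^{-t}$ in $R(V,J_zV,J_zV,V)$. It is the holomorphic sectional curvature of $\nabla$, plus terms in $\Phi$ and the torsion. Each of the latter contains a factor $|V|^2$ or $\omega(V,J_zV)=|V|^2z$. By Lemma~\ref{l:dual} the coefficient is zero. So the holomorphic sectional curvature of $\nabla$, as a quartic form, is divisible by $|V|^2$.

For $k=1$, the equation $T=0$ says that $\Omega$ is a strictly pseudoconvex CR manifold, and $\nabla$ is its Tanaka--Webster connection. The divisibility says that its Chern--Moser tensor vanishes \cite{We}. As $\dim\Omega\ge5$, it is locally CR-equivalent to the Heisenberg group \cite{CM}.

For $k=3$, the divisibility forces the holomorphic sectional curvatures of $\cR^+$ and $\cR^-$ to be opposite constants. Both have mean $4\kappa$. So $\kappa=0$, and the K\"ahler tensors $\cR^\pm$ vanish. We can then absorb $\tau$ into $\nabla_z$. Now $\tilde R=0$ on $\gv\times\gv$, and hence everywhere, as in Step~5. A parallel frame has the brackets of $N$; those on $\gz\times\gz$ vanish by the Jacobi identity.

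Thus, in a suitable scale, $\theta$ is a left-invariant coframe of $N$, and $g=g_0+O(e^{-t})$. Suppose $g-g_0$ has a leading term of order $e^{-\alpha t}$ with $\alpha\le2$. Freezing its coefficients at a point of $\Omega$ gives an $N$-invariant variation, which is admissible by Lemma~\ref{l:dual}. As $Q\ge3$, it vanishes by Lemma~\ref{l:inv}. So $g=g_0+o(e^{-2t})$. By Lemma~\ref{l:var}(c) the $t$-lines are standard, and the Riccati equation gives $g=g_0$. By analyticity, $M$ is Damek--Ricci.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The compact case is \cite{Sz}, and the case $n\le4$ is \cite{L, Wa}. So let $M$ be as above, with $p>0$ and $n>4$. By Propositions~\ref{p:special} and~\ref{p:13} we may assume that $k\ge2$ and that $M$ has no special rays.

For a distance function or a horofunction $f$, let $\mu_f(x)$ be the maximum of $|R'|$, taken along the gradient lines of $f$, over the closed unit ball about $x$. In a nonsymmetric Damek--Ricci space, take the horofunction of a point other than $\infty$. Then $\mu_f$ is a positive constant on the vertical geodesic to that point. There are finitely many Damek--Ricci spaces of dimension $n$; let $\mu_0$ be the least of these constants. By Propositions~\ref{p:limit} and~\ref{p:special}, the following holds in every manifold with density $\Theta$:
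\begin{quote}
if $\sup\mu_b<\mu_0$ along a $b$-ray, then the manifold is Damek--Ricci, the $b$-lines are vertical, and $\mu_b\equiv0$.
\end{quote}

Let $f=d(o,\cdot)$. Since no ray is special, in the limit along a ray from $o$ the point $o$ goes to $\infty$. So $\mu_f\to0$ along each such ray. We claim that the convergence is uniform. If not, there are $0<\ve<\mu_0$ and rays $\gamma_j\to\gamma$ from $o$ on which $\mu_f$ exceeds $\ve$ at arbitrarily late times. Choose $t_0$ so that $\mu_f<\ve$ on $\gamma([t_0,\infty))$. Let $t_j>t_0$ be the first time at which $\mu_f(\gamma_j(t_j))=\ve$. Then $t_j\to\infty$. In a limit of $(M,\gamma_j(t_j))$ we get a horofunction $b$ with $\mu_b\le\ve$ on a $b$-ray, and $\mu_b=\ve$ at its origin. This contradicts the statement above.

By the same statement, every limit of $(M,f)$ at points going to infinity is a Damek--Ricci space with $\nabla f=H$. So on a large sphere, $(R,\nabla f)$ is uniformly close to the $\mathrm O(n)$-orbit of a single pair $(R_0,H)$. Projecting to this orbit reduces the structure group of $TS^{n-1}$ to the connected group of orthogonal automorphisms of $N$.

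In particular, $S^{n-1}$ has a field of $k$-planes, with $k<p$. It therefore has $k$ independent vector fields \cite[Section~27]{St}. Let $d_k\ge k+1$ be the dimension of an irreducible module for the Clifford algebra of $\gz$. By Adams's theorem \cite{A}, $d_k$ divides $n$. It also divides $p$, and hence $k+1$. So $k=3$ or $k=7$.

Suppose $k=7$. Then $8\mid n$, and $n\ge24$ as the limit is nonsymmetric. The structure group is covered by $\mathrm{Spin}(7)\times\mathrm{SO}(l_+)\times\mathrm{SO}(l_-)$, acting on $\br^7\oplus(\br^8\otimes\br^{l_+})\oplus(\br^8\otimes\br^{l_-})$. Since $\pi_{n-2}(\mathrm{SO}(n))=0$, the group $\pi_{n-2}(\mathrm{SO}(n-1))$ is generated by the clutching class of $TS^{n-1}$, which has order at most two. The last two factors contribute multiples of eight to this class. So it comes from $\pi_{n-2}(\mathrm{SO}(8))$, and $S^{n-1}$ has $n-9$ independent vector fields. This contradicts \cite{A}.

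Hence $k=3$, and $n\ge12$. If $n=12$, then $\gv_+$ is a field of $4$-planes on $S^{11}$, which has only three independent vector fields. So $n>12$, and Proposition~\ref{p:13} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cor}]
The first assertion follows from Lemma~\ref{l:density} and Theorem~\ref{t:main}. A nonsymmetric Damek--Ricci space has dimension at least $7$. Its isometry group fixes $\infty$ and is not unimodular, so it has no lattices. Its curvature tensor is not Osserman \cite{BTV}, and so does not satisfy the duality principle \cite{NR1, NR2}. The second assertion now follows from Theorem~\ref{t:main}, applied to the universal cover.
\end{proof}

\end{document}
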